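\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\usepackage[a4paper,total={5.5in,8.5in}]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\setlist[enumerate]{label=(\arabic*),leftmargin=*}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
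\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Gr}{Gr}

\title{Newton polytopes and open orbits in quiver moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we show that the dual canonical, dual semicanonical and Mirkovi\'c--Vilonen bases have the same Newton polytopes, given by flags in generic modules over the preprojective algebra. We deduce that a dual canonical basis vector is real if and only if its component in Lusztig's lagrangian contains an open orbit, that the three bases agree on such components, and that products with a real vector are governed by $\Ext^1$. This settles conjectures of Geiss--Schr\"oer, Geiss--Leclerc--Schr\"oer and Lapid--M\'inguez. We also prove, in every finite type, that the Mirkovi\'c--Vilonen basis contains the cluster monomials.
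\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is Lusztig's lagrangian subvariety in the cotangent space to the representations of a quiver, together with the bases indexed by its irreducible components. Our aim is to make precise, and to prove, the expectation that the multiplicative behaviour of the dual canonical basis can be read off from the deformation theory of the generic points of this lagrangian.

\medskip

Let $Q$ be a quiver without loops, $\mathfrak n$ the positive part of the associated Kac--Moody algebra, and $\cA$ the graded dual of $U(\mathfrak n)$. The points of Lusztig's lagrangian are the nilpotent modules over the preprojective algebra $\Pi$. Each component $Z$ gives a dual canonical basis vector $b_Z\in\cA$ and a dual semicanonical basis vector $\rho_Z$ \cite{Lu91,Lu00,KS}. In Dynkin type it also gives a Mirkovi\'c--Vilonen (MV) basis vector \cite{BKK}. These three bases are different in general.

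A vector $b_Z$ is called \emph{real} if its square is again in the dual canonical basis. Leclerc \cite{Lec} discovered that this can fail. A component is called \emph{rigid} if it contains an open orbit. The following has been conjectured.
\begin{itemize}
\item The vector $b_Z$ is real if and only if $Z$ is rigid. In that case $b_Zb_{Z'}$ is a basis vector exactly when $\Ext^1_\Pi$ vanishes generically on $Z\times Z'$. This goes back to Geiss--Schr\"oer \cite{GS}. In type $A$ it concerns the irreducibility of parabolic induction for $p$-adic general linear groups, and it was formulated and studied in that form by Lapid--M\'inguez \cite{LM1,LM2}.
\item If $Z$ is rigid then $b_Z=\rho_Z$. This is the \emph{open orbit conjecture} of Geiss--Leclerc--Schr\"oer \cite[\S18]{GLS2}.
\item The MV basis contains all cluster monomials \cite{AK,BKK}.
\end{itemize}
Kang--Kashiwara--Kim--Oh \cite{KKKO} and Qin \cite{Qin} showed that cluster monomials are dual canonical. This takes care of the rigid components that can be reached from a standard seed by mutations. Lapid--M\'inguez \cite{LM1} proved that reality and rigidity are equivalent for regular multisegments, and Baumann--Gaussent--Littelmann \cite{BGL} found the monomials of certain clusters in the MV basis. See also \cite{CCJ} for recent work comparing the additive and monoidal sides.

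\medskip

We prove the three conjectures, without any reachability assumption. Our starting point is the work of Bozec--Calaque--Scherotzke \cite{BCS}, where the cotangent stack to quiver representations is identified with the derived moduli of preprojective modules, and lagrangian subvarieties arise as images of relative critical loci. Modules with a flag form such a locus, for the zero potential, and its tangent complex is our main tool. The types of the flags in a module span a polytope. On the other side, an element of $\cA$ has a Newton polytope in the coordinates attached to any word in the vertices of $Q$.

\begin{theorem*}[Theorems \ref{thm:vertex} \& \ref{thm:can}, Corollary \ref{cor:MVADE}]
For every component $Z$ and every word, the Newton polytopes of $b_Z$ and $\rho_Z$ are equal to the polytope of flags in the generic module of $Z$. In Dynkin type the same is true of the MV basis vector.
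\end{theorem*}

This gives access to the first two conjectures.

\begin{theorem*}[Theorems \ref{thm:open}, \ref{thm:product} \& \ref{thm:real}]
Let $Q$ be any finite quiver without loops.
\begin{enumerate}
\item The vector $b_Z$ is real if and only if $Z$ is rigid.
\item If $Z$ is rigid then $b_Z=\rho_Z$.
\item If $Z$ is rigid and $Z'$ is arbitrary, then $b_Zb_{Z'}$ is a basis vector if and only if $\Ext^1_\Pi$ vanishes generically on $Z\times Z'$. The head and the socle of the corresponding product of simple quiver Hecke modules are indexed by the two generic extensions of $Z$ and $Z'$.
\end{enumerate}
\end{theorem*}

The argument for the MV basis takes place in the affine Grassmannian, and does not require the root system to be simply laced.

\begin{theorem*}[Corollaries \ref{cor:MVADE} \& \ref{cor:cluster}]
In every finite type, the MV basis contains all cluster monomials. In types $A$, $D$, $E$ it contains $\rho_Z$ for every rigid component $Z$.
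\end{theorem*}

We do not address the question of whether every rigid component is reachable. Let us list the new ingredients, along with the earlier ideas on which they draw.
\begin{itemize}
\item A component is determined by any one vertex of its polytope, together with a direction exposing that vertex. We prove this by comparing two sections with the same top Chern class, in the spirit of Mukai's connectedness argument \cite{Muk}. Polytopes of submodules were studied by Baumann--Kamnitzer--Tingley \cite{BKT} and Fei \cite{Fei}.
\item Rigidity, and morphisms out of a rigid module, can be read off from the polytopes. These statements are preprojective counterparts of results of Fei \cite{Fei} and Asai--Iyama \cite{AI} on general presentations.
\item The degree of an $R$-matrix is bounded from below in terms of the polytopes.
\item The MV bases of Langlands dual groups satisfy a reciprocity law. It is modelled on the reciprocity and valuative independence of theta functions due to Cheung--Magee--Mandel--Muller \cite{CMMM}. The proof uses functions on the affine Grassmannian of the kind introduced by Kamnitzer \cite{Kam} and Goncharov--Shen \cite{GoSh}.
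\end{itemize}

\subsection*{Outline of the paper}

\[
\xymatrix@C=2em{
\text{Section \ref{sec:motiv}}\ar@{.>}[r]&\text{Section \ref{sec:flags}}\ar[r]&\text{Section \ref{sec:can}}\ar[r]&\text{Section \ref{sec:MV}}\\
&\text{Section \ref{sec:recap}}\ar[u]&\text{Appendix \ref{app}}\ar[u]&
}
\]

Section \ref{sec:motiv} shows the mechanism on the Kronecker quiver and is not used afterwards. Section \ref{sec:recap} collects the known results that we need. Section \ref{sec:flags} is the geometric core: we study deformations of flagged modules and prove the statement on vertices. In section \ref{sec:can} we pass to the canonical basis, using a lemma on $R$-matrices proved in the appendix. Section \ref{sec:MV} deals with the MV basis. A reader interested only in cluster monomials can go there directly after \S\ref{ss:newton}.

\section{Motivation: two components for the Kronecker quiver}\label{sec:motiv}

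Let $(\alpha_i,\alpha_j)$ be the symmetric Cartan matrix of $Q$. A word $\bi=(i_1,\dots,i_r)$ in the vertices defines a unimodular bilinear form on $\Z^r$,
\begin{equation}\label{eq:form}
\langle a,a'\rangle=\sum_k a_ka'_k+\sum_{l<k}(\alpha_{i_k},\alpha_{i_l})\,a_ka'_l\,.
\end{equation}
If $a$ and $a'$ have \emph{weights} $\alpha=\sum a_k\alpha_{i_k}$ and $\beta=\sum a'_k\alpha_{i_k}$, then
\begin{equation}\label{eq:sym}
\langle a,a'\rangle+\langle a',a\rangle=(\alpha,\beta)\,.
\end{equation}
A \emph{flag of type $a$} in a module $N$ is a chain of submodules $0=N^0\subseteq\dots\subseteq N^r=N$ with $N^k/N^{k-1}\simeq S_{i_k}^{a_k}$, where $S_i$ is the simple module at $i$.

Take the Kronecker quiver and $\bi=(1,2,1,2)$. The module with socle $S_1^2$ and top $S_2$ has an open orbit. Its flags have types $s=(2,1,0,0)$ and $(j,0,2-j,1)$ for $0\le j\le2$. The linear form $\langle s,a\rangle=a_2$ reaches its maximum only at $s$.

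The modules with socle $S_1$ and top $S_2$ are parametrized by $\mathbb P^1$. Their flags have types $s=(1,1,0,0)$, $(1,0,0,1)$ and $(0,0,1,1)$. This time $\langle s,a\rangle=a_2-a_1$ is maximal along a whole edge of the triangle.

We will see that this dichotomy always detects open orbits, and that for the Newton polytope of $b_Z$ it detects reality. The main difficulty is to show that the two polytopes are the same.

\section{Lusztig's lagrangian and its bases}\label{sec:recap}

This section only contains known material. We work over $\C$, and $Q$ is a finite quiver without loops with vertex set $I$.

\subsection{Newton polytopes}\label{ss:newton}

Let $e_i$ be the Chevalley generators of $\mathfrak n$, and let $\cA=\bigoplus_\alpha\cA_\alpha$ be the graded dual of $U(\mathfrak n)$. Reversing the products of the $e_i$ gives an involution $f\mapsto f^*$ of $\cA$. For a word $\bi$ and $a\in\N^r$, write $e^{(a)}=e_{i_1}^{(a_1)}\cdots e_{i_r}^{(a_r)}$ for the product of divided powers. The map
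\[
f\longmapsto f_\bi=\sum_a f(e^{(a)})\,t^a
\]
is an algebra morphism $\cA\to\C[t_1,\dots,t_r]$. We denote by $\Newt_\bi(f)$ the Newton polytope of $f_\bi$. A \emph{monomial order} is a total order on $\Z^r$ compatible with addition, and $\lead(f)$ is then the largest exponent of $f_\bi$.

\begin{definition}
A homogeneous basis of $\cA$ is \emph{valuatively independent} if, whenever a basis vector $b$ occurs in a homogeneous $f\in\cA$, we have $\Newt_\bi(b)\subseteq\Newt_\bi(f)$ for every word $\bi$.
\end{definition}

A word is \emph{$d$-long} if it is a concatenation of $d$ words, each containing every vertex. We say \emph{long} when $d$ is large compared with all the dimensions under discussion. The polytope for $\bi$ is the face of the polytope for $\bi\bj$ on which the new coordinates vanish. Inclusions of polytopes can therefore be checked on long words.

\subsection{Preprojective modules and the semicanonical basis}

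Write $h:h'\to h''$ for the arrows of the doubled quiver, $\bar h$ for the opposite arrow, and choose signs with $\epsilon(\bar h)=-\epsilon(h)$. The algebra $\Pi$ is defined by the relations $\sum_{h''=i}\epsilon(h)x_hx_{\bar h}=0$. All modules are finite dimensional and nilpotent. Those of dimension vector $\alpha$ form Lusztig's lagrangian $\Lambda_\alpha$, which has pure dimension $\dim\GL_\alpha-(\alpha,\alpha)/2$ \cite[\S12]{Lu91}. A \emph{component} is an irreducible component of some $\Lambda_\alpha$. We write $D$ for the linear duality on modules.

The spaces $\Hom(M,N)$ and $\Ext^1(M,N)$ are the first two cohomology groups of
\[
C(M,N)=\Big(\bigoplus_i\Hom(M_i,N_i)\xrightarrow{d^0}\bigoplus_h\Hom(M_{h'},N_{h''})\xrightarrow{d^1}\bigoplus_i\Hom(M_i,N_i)\Big),
\]
where $(d^0f)_h=x_hf-fx_h$ and $d^1g=\sum_h\epsilon(h)(x_hg_{\bar h}+g_hx_{\bar h})$. The trace identifies $C(M,N)$ with $C(N,M)^\vee[-2]$. Using lower case letters for dimensions, we get $\ext^1(M,N)=\ext^1(N,M)$ and Crawley-Boevey's formula \cite{CB}
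\begin{equation}\label{eq:CB}
\hom(M,N)+\hom(N,M)-\ext^1(M,N)=(\dim M,\dim N)\,.
\end{equation}
In particular the orbit of $M$ is open if and only if $M$ is \emph{rigid}, meaning that $\Ext^1(M,M)=0$. We then also write $M$ for the closure of its orbit.

Fix a word $\bi$, and let $\Newt_\bi(N)$ be the convex hull of the types of the flags in $N$. Flags are stable under termwise sums and intersections. If $N$ has a flag, it thus has a smallest one and a largest one. The latter is the \emph{socle flag}, in which $N^k/N^{k-1}$ is the $S_{i_k}$-isotypic part of the socle of $N/N^{k-1}$. We denote its type by $s(N)$. Socle flags are preserved by morphisms and restrict to the socle flags of submodules. A module of total dimension at most $d$ has a flag for every $d$-long word.

Having a flag of a given type is a closed condition. Hence each component $Z$ has a dense $\GL_\alpha$-stable subset $Z^\circ$, open in $\Lambda_\alpha$, on which the set of types is constant. We write $\Newt_\bi(Z)$, $s(Z)$, $\hom(M,Z)$ and so on for generic values. We need two facts.
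\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} For each module $N$ there is $\varphi_N\in\cA$ such that $\varphi_N(e^{(a)})$ is the Euler characteristic of the variety of flags of type $a$ in $N$. One has $\varphi_M\varphi_N=\varphi_{M\oplus N}$. The generic values $\rho_Z$ of $\varphi$ on the components form the dual semicanonical basis of $\cA$ \cite{Lu00,GLS1}.
\item\label{S2} If the modules of $Z$ have flags, then $Z$ is determined by $s(Z)$, which is its string parameter in the crystal $B(\infty)$ \cite[\S5]{KS}. Applying $D$, it is also determined by the generic type of the smallest flag.
\end{enumerate}

\subsection{The canonical basis}

Let $\cA_v$ be the graded dual of Lusztig's quantization $\mathbf f$ of $U(\mathfrak n)$. The coproduct of $\mathbf f$ \cite[\S1]{LuBook} gives the product
\begin{equation}\label{eq:shuffle}
(fg)(e^{(a'')})=\sum_{a+a'=a''}v^{\langle a,a'\rangle}f(e^{(a)})\,g(e^{(a')})\,,
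\end{equation}
for which $*$ is an anti-automorphism. The monomial $e^{(a)}$ is the class of a semisimple complex on the space of representations of $Q$, namely the direct image of the constant sheaf on the variety of flagged representations. The simple perverse summands $P_Z$ of these complexes are indexed by the components. The dual canonical basis vector $\bb_Z\in\cA_v$ sends $e^{(a)}$ to the graded multiplicity of $P_Z$. We write $b_Z\in\cA$ for its value at $v=1$.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} The values $\bb_Z(e^{(a)})$ lie in $\N[v^{\pm1}]$ and are invariant under $v\mapsto v^{-1}$. The basis is stable under $*$ and has structure constants in $\N[v^{\pm1}]$. The $b_Z$ form a $\Z$-basis of the lattice of forms that are integral on all the $e^{(a)}$ \cite[\S14]{LuBook}.
\item\label{C2} The singular support of $P_Z$ contains $Z$ \cite[\S6.2]{KS}. If $\bb_Z(e^{(a)})\ne0$, then every module in that singular support has a flag of type $a$ \cite[\S13]{Lu91}.
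\end{enumerate}

The $\bb_Z$ are also the classes of the self-dual simple modules $L_Z$ over the quiver Hecke algebras, the product being the convolution $\circ$ and the grading shift being $q=v^{-1}$ \cite{VV}. The next statement gathers results of \cite[\S\S3--4]{KKKO}, where $\Lambda(L,L')$ denotes the degree of the renormalized $R$-matrix $L\circ L'\to L'\circ L$.

\begin{theorem}[\cite{KKKO}]\label{thm:KKKO}
Let $b_Z$ be real, of weight $\alpha$. Then $\Lambda(L_Z,L_Z)=0$. For a component $Z'$, let $d^+(Z')$ and $d^-(Z')$ be the largest and smallest exponents of $v$ in the expansion of $\bb_Z\bb_{Z'}$ in the basis, and set $\delta=d^+-d^-$.
\begin{enumerate}
\item Each of the powers $v^{d^+(Z')}$ and $v^{d^-(Z')}$ appears in only one coefficient, and equals that coefficient. The corresponding basis vectors are the classes of the head and of the socle of $L_Z\circ L_{Z'}$. In particular the product has a single term if and only if $\delta(Z')=0$.
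\item If $Z''$ indexes the head, then $d^+(Z'')=d^+(Z')+(\alpha,\alpha)/2$.
\item If $\bb_{Z''}$ occurs in $\bb_Z\bb_{Z'}$, then $\delta(Z'')\le\max(\delta(Z')-1,0)$.
\end{enumerate}
\end{theorem}

\section{The lagrangian of flags}\label{sec:flags}

\subsection{Diagrams and obstructions}

Fix a word $\bi$. We need an abelian category that contains flagged modules, and hence also the quotient of a flag by a smaller one.

\begin{definition}
A \emph{diagram} is a graded $\C[\tau]$-module $X=\bigoplus_{k>0}X^k$, with $\deg\tau=1$, whose pieces are finite dimensional and $I$-graded. We require $\tau:X_j^{k-1}\to X_j^k$ to be bijective unless $k\le r$ and $j=i_k$. In addition $X$ carries $\C[\tau]$-linear maps $x_h:X_{h'}\to X_{h''}$ of degree $-1$ satisfying the preprojective relations. Its \emph{type} $a(X)\in\Z^r$ is given by $a(X)_k=\dim X^k-\dim X^{k-1}$.
\end{definition}

A diagram amounts to the $r$ spaces $X^k_{i_k}$ and finitely many maps between them, induced by $\tau$ and the $x_h$. Diagrams are thus the representations of a finite quiver with relations, and the type carries the same information as the dimension vector. A flagged module is a diagram on which $\tau$ is injective, the underlying module being $X^r$.

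For a flagged module $N$ and a diagram $X$, define
\[
K(N,X)=\Big(\bigoplus_i\Hom^0(N_i,X_i)\to\bigoplus_h\Hom^{-1}(N_{h'},X_{h''})\to\bigoplus_i\Hom^{-1}(N_i,X_i)\Big).
\]
Here $\Hom^p$ denotes $\C[\tau]$-linear maps of degree $p$, and the differentials are $d^0$ and $\tau d^1$, with $d^0,d^1$ as before. We write $K^p(N,X)$, $Z^p(N,X)$ and $H^p(N,X)$ for the terms, cocycles and cohomology. The space $H^0(N,X)$ consists of the morphisms of diagrams. Since $N$ is free over $\C[\tau]$, with $a(N)_k$ generators in $N^k_{i_k}$, the functor $K(N,-)$ is exact and
\begin{equation}\label{eq:euler}
\dim H^0(N,X)-\dim H^1(N,X)+\dim H^2(N,X)=\langle a(N),a(X)\rangle\,.
\end{equation}

If $M$ and $N$ are both flagged modules, $K(M,N)$ is a subcomplex of $C(M,N)$. Its orthogonal for the trace pairing is $K(N,M)$. Indeed, flag-preserving maps are orthogonal to those that strictly lower the flags, and in degree $1$ these two conditions agree because $Q$ has no loops. We obtain an exact sequence
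\begin{multline}\label{eq:les}
0\to H^0(M,N)\to\Hom(M,N)\to H^2(N,M)^\vee\\
\to H^1(M,N)\to\Ext^1(M,N)\to H^1(N,M)^\vee.
\end{multline}

\begin{remark}
Let $\mathcal Y$ be the stack of representations of $Q$ and $\mathcal X\to\mathcal Y$ that of flagged representations. Flagged $\Pi$-modules are the points of the conormal lagrangian $\mathbf T^*_{\mathcal X}\mathcal Y\to\mathbf T^*\mathcal Y$ of \cite[\S4]{BCS}. Its tangent complex at $N$ is $K(N,N)[1]$, and \eqref{eq:les} for $M=N$ expresses the non-degeneracy of the lagrangian structure.
\end{remark}

Let $\widetilde\Lambda_a$ be the scheme of flagged module structures on a fixed flagged graded vector space of type $a$. It is the zero locus of a quadratic map $K^1\to K^2$, whose differential at $N$ is the second differential of $K(N,N)$. If $H^2(N,N)=0$, then $\widetilde\Lambda_a$ is therefore smooth at $N$, with tangent space $Z^1(N,N)$.

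\begin{lemma}\label{lem:obs}
If $H^2(N,X)\neq0$, then $X$ has a quotient isomorphic to $F/N$, where $F$ is a flag in the underlying module of $N$ that strictly contains the given one. In particular $H^2(N,-)=0$ for a socle flag.
\end{lemma}

\begin{proof}
Set $\overline N=\bigoplus_{k\in\Z}N^r/N^k$, on which $\tau$ and the $x_h$ act. The space $\Hom^{-1}(N,\overline N)$ consists of the endomorphisms of the vector space $N^r$ modulo those that strictly lower the flag, so it carries a trace. The resulting pairing between $\Hom^{-1}(N_i,X_j)$ and $\Hom^0(X_j,\overline N_i)$ is perfect: a generator of $N_i$ of degree $l$ contributes $X_j^{l-1}$ to the first space and its dual to the second.

Transposing the differential, we identify $H^2(N,X)^\vee$ with the space of $I$-graded $\psi\in\Hom^0(X,\overline N)$ such that each $g_h=x_h\psi-\psi x_h$ is killed by $\tau$. In each degree, $\tau$ is bijective at one of the two distinct vertices $h'$ and $h''$. Thus $\tau g_h=g_h\tau=0$ forces $g_h=0$. The image of a nonzero such $\psi$ is a quotient diagram of $X$. It is of the form $F/N$, where $F^k\subseteq N^r$ is the preimage of $\psi(X^k)$.
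\end{proof}

\subsection{Optimal flags}

Let $c$ be a rational linear form on $\Z^r$, and write $c(X)=c(a(X))$. A flag in a module $N$ is \emph{optimal} if it maximizes $c$. Since $a(F+F')+a(F\cap F')=a(F)+a(F')$, optimal flags are stable under sums and intersections. There is thus a smallest optimal flag $N^-$ and a largest one $N^+$. In particular, a vertex of $\Newt_\bi(N)$ is the type of exactly one flag. It follows that
\begin{equation}\label{eq:vertexone}
\Newt_\bi(\varphi_N)=\Newt_\bi(N)\,,\quad\text{with coefficient $1$ at each vertex.}
\end{equation}
Let $\prec_c^+$, resp.~$\prec_c^-$, be the monomial order that compares the values of $c$ first and breaks ties by the lexicographic order, resp.~by its opposite. The leading exponent of $\varphi_N$ for $\prec_c^\pm$ is $a(N^\pm)$.

Call a diagram $X$ \emph{semistable} if $X^r=0$, $c(X)=0$, and $c(X')\le0$ for all subdiagrams $X'$. The diagram $W(N)=N^+/N^-$ is semistable, because its subdiagrams correspond to flags in $N$.

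\begin{lemma}\label{lem:opt}
\begin{enumerate}
\item If $X$ is semistable, or is a module with an optimal flag, then $H^2(N^+,X)=0$.
\item The image of a morphism from $N^+$ to a semistable diagram is a quotient of $W(N)$, and $c$ vanishes on this image.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), every quotient $X''$ of $X$ with $(X'')^r=0$ has $c(X'')\ge0$. On the other hand $c(F/N^+)<0$ for every flag $F\supsetneq N^+$, so Lemma \ref{lem:obs} applies. In (2), the kernel is a flag in $N$, so $c\ge0$ on the image. By semistability $c\le0$ on the image. The kernel is therefore optimal, and contains $N^-$.
\end{proof}

\subsection{Crossing a wall}

\begin{proposition}\label{prop:wall}
Let $Z_1,Z_2$ be components whose modules have flags, and let $N_j\in Z_j^\circ$. If $a(N_1^+)=a(N_2^+)$, then $a(N_1^-)=a(N_2^-)$.
\end{proposition}

\begin{proof}
Set $a=a(N_1^+)$. By symmetry it suffices to show that $W(N_2)$ has a quotient of the same type as $W(N_1)$. We view $N_1^+$ and $N_2^+$ as two points $x_1,x_2\in\widetilde\Lambda_a$, that is, as two structures on the same free $\C[\tau]$-module $V$.

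\medskip

(i) \emph{A moduli space.} Consider the pairs $(X,\phi)$, where $X$ is a semistable diagram of the same type as $W(N_1)$ and $\phi\in\bigoplus_i\Hom^0(V_i,X_i)$. We require that no proper subdiagram $X'$ with $c(X')=0$ contains the image of $\phi$.

A pair $(X,\phi)$ is a representation of the quiver of diagrams, extended by a one-dimensional framing vertex with $a_k$ arrows to the vertex $k$. Let $\ell$ denote the total dimension at the other vertices, and take $m\gg0$. Consider the weight that equals $mc-\ell$ on diagrams and $\ell(X)$ on the framing vertex. Our conditions say exactly that this weight is negative on all proper nonzero subrepresentations, and it never vanishes on those. By \cite{King}, the pairs have a fine moduli scheme $\mathcal M$, projective over the affine quotient.

For $j=1,2$, the complexes $K(N_j^+,X)$ form a complex of vector bundles on $\mathcal M$. Its terms $K^0,K^1,K^2$ do not depend on $j$. Its second differential is onto by Lemma \ref{lem:opt}(1). The kernels $E_1,E_2\subseteq K^1$ are thus vector bundles with the same rank $n$ and the same Chern classes.

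The bundle $E_j$ has the section $\sigma_j=d^0\phi$, which vanishes where $\phi:N_j^+\to X$ is a morphism. By Lemma \ref{lem:opt}(2) and the condition on $\phi$, such a morphism is onto and factors through $W(N_j)$. In particular $\sigma_1$ vanishes at a single point, given by the projection $\phi_1:N_1^+\to W(N_1)$. We have to show that $\sigma_2$ has a zero.

\medskip

(ii) \emph{A projective subvariety.} Let $U\subseteq\widetilde\Lambda_a$ be the connected component of $x_1$ in the preimage of $Z_1^\circ$. For $x\in U$, with underlying module $N_x$, the given flag has the type of $N_x^+$ and so is equal to it. By Lemma \ref{lem:opt}(1), $U$ is smooth. The flag $N_x^-$ is the only one of its type, so by Zariski's main theorem it depends algebraically on $x$. We get a morphism
\[
\Psi:U\longrightarrow\mathcal M\,,\qquad x\longmapsto\big(W(N_x),\phi_x\big),
\]
where $\phi_x$ is the projection.

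An oriented cycle in the quiver of diagrams involves at least one $x_h$. It acts nilpotently on $W(N_x)$, because $N_x$ is nilpotent. Traces of cycles generate the invariants \cite{LBP}, so $\Psi(U)$ lies over one point of the affine quotient. Its closure $\mathcal V$ is therefore an irreducible projective variety.

\medskip

(iii) \emph{Its dimension.} The map $\phi_x$ is a morphism for the structure $x$, so that $\sigma_1(\Psi(x))=\phi_x\circ(x-x_1)$. The derivative of $\Psi^*\sigma_1$ at $x_1$ is thus
\[
Z^1(N_1^+,N_1^+)\longrightarrow Z^1\big(N_1^+,W(N_1)\big)\,,\qquad\xi\longmapsto\phi_1\circ\xi\,.
\]
This map is onto, because $K(N_1^+,-)$ is exact and $H^2(N_1^+,N_1^-)=0$. Its target is the fiber of $E_1$. Hence the differential of $\Psi$ has rank at least $n$, and $\dim\mathcal V\ge n$.

Since $\sigma_1$ has exactly one zero on $\mathcal V$, we conclude that $\dim\mathcal V=n$ and that $c_n(E_1)$ has positive degree on $\mathcal V$ \cite[\S14.1]{Ful}. So does $c_n(E_2)$, and $\sigma_2$ must vanish somewhere.
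\end{proof}

\begin{theorem}\label{thm:vertex}
Fix a word and a monomial order. The exponents $\lead(\rho_Z)$, for the components $Z$ whose modules have flags, are pairwise distinct. Every module $N$ with a flag lies in the component $Z$ such that $\lead(\rho_Z)=\lead(\varphi_N)$. The dual semicanonical basis is valuatively independent.
\end{theorem}

\begin{proof}
On the finite set of exponents of a given weight $\alpha$, the order is induced by a rational linear form $c$. Assume that $\lead(\rho_{Z_1})=\lead(\rho_{Z_2})$, and take $N_j\in Z_j^\circ$. Then $a(N_1^+)=a(N_2^+)$.

The total dimension $\ell$ is a linear form on types, strictly increasing on flags. Consider the forms $c-u\ell$ as $u$ increases from $0$. There are finitely many critical values of $u$, all rational, at which $N_1$ or $N_2$ has several optimal flags. As $u$ crosses such a value, the optimal flag jumps from $N_j^+$ to $N_j^-$. By Proposition \ref{prop:wall} the types of the two optimal flags stay equal. For $u\gg0$ these are the smallest flags, and \ref{S2} gives $Z_1=Z_2$.

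For the second claim let $a=\lead(\varphi_N)$. Let $U_a\subseteq\widetilde\Lambda_a$ be the open set of modules that have no flag of type $\succ a$. It is smooth of dimension $\dim K^1-\dim K^2$, by Lemma \ref{lem:opt}(1). The stabilizer $P\subseteq\GL_\alpha$ of the flag has dimension $\dim K^0$. The map $\GL_\alpha\times^PU_a\to\Lambda_\alpha$ is injective, and its source has pure dimension $\dim\GL_\alpha-\langle a,a\rangle=\dim\Lambda_\alpha$. So $N$ lies in a component whose generic leading exponent is $a$.

Finally, take a long word and assume that $\rho_Z$ occurs in $f$. Distinct leading terms cannot cancel, so $\lead(\rho_Z)\preceq\lead(f)$ for every monomial order. This means that $\Newt_\bi(\rho_Z)\subseteq\Newt_\bi(f)$.
\end{proof}

\subsection{Rigid modules}

\begin{proposition}\label{prop:hom}
Let $M$ be rigid, let $N$ be any module, and take a long word. Optimal flags are taken with respect to $\theta=\langle s(M),-\rangle$.
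\begin{enumerate}
\item The maximum of $\theta$ on $\Newt_\bi(N)$ is $\hom(M,N)$.
\item For every extension $0\to M\to E\to N\to0$, we have $a(E^+)=s(M)+a(N^+)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Give $M$ its socle flag. By \eqref{eq:euler} and Lemma \ref{lem:obs}, every flag $F$ in $N$ satisfies
\begin{equation}\label{eq:bound}
\theta(F)=\dim H^0(M,F)-\dim H^1(M,F)\le\hom(M,N)\,.
\end{equation}
Choose an extension $0\to M^n\to X\to N\to0$ with $\Ext^1(X,M)=0$. The universal extension will do, as $M$ is rigid. Give $X$ its socle flag. Then \eqref{eq:les} shows that $H^0(M,X)=\Hom(M,X)$ and $H^1(M,X)=0$, and likewise with $M$ in place of $X$. The image $F_0$ of the flag of $X$ is a flag in $N$ of type $s(X)-ns(M)$. Hence
\[
\theta(F_0)=\hom(M,X)-n\hom(M,M)=\hom(M,N)\,,
\]
which proves (1).

Let $F$ be any optimal flag. Then $H^1(M,F)=0$ by \eqref{eq:bound}, so $H^1(F,M)\to\Ext^1(N,M)$ is onto by \eqref{eq:les}. The class of $X$ is thus represented by a cocycle compatible with the flags. This gives a flag in $X$ with image $F$. It is contained in the socle flag, so $F\subseteq F_0$. We have shown that $a(N^+)=s(X)-ns(M)$ for every choice of $X$.

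For (2), choose such an extension $0\to M^n\to X\to E\to0$ for $E$. The kernel of $X\to N$ is $M^{n+1}$, and we apply the last formula to both $E$ and $N$.
\end{proof}

By (2) and Theorem \ref{thm:vertex}, all extensions $0\to M\to E\to N\to0$ with $N$ generic in $Z$ lie in the component whose leading exponent for $\prec_\theta^+$ is $s(M)+a(N^+)$. We denote this component by $M*Z$, and set $Z*M=D(DM*DZ)$. These are the generic extensions studied by Aizenbud--Lapid \cite{AL}.

\begin{proposition}\label{prop:crit}
Let $Z$ be a component whose modules have total dimension $d$, and let $\bi$ be $2d$-long. Then $Z$ is rigid if and only if $\theta=\langle s(Z),-\rangle$ reaches its maximum on $\Newt_\bi(Z)$ only at $s(Z)$.
\end{proposition}

\begin{proof}
Let $\alpha$ be the weight of $Z$. If $M\in Z$ is rigid, then $\theta(s(M))=(\alpha,\alpha)/2=\hom(M,M)$. Equality in \eqref{eq:bound} for $N=M$ forces the identity to lie in $H^0(M,F)$, so that $F$ is the socle flag.

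For the converse, let $U\subseteq\widetilde\Lambda_{s(Z)}$ be the preimage of $Z^\circ$. Its points carry their socle flags, so $U$ is smooth and $H^2(N,-)=0$ for $N\in U$. Let $\mathcal T$ be the class of diagrams all of whose nonzero quotients have $\theta>0$.

We first check that every $N\in U$ lies in $\mathcal T$. Write $\bi$ as a concatenation of two $d$-long words, the first one of length $r_0$. Then $N^{r_0}=N^r$, and $\theta$ only involves the first $r_0$ coordinates. Given a proper subdiagram $F\subset N$, we can complete $F^1\subseteq\dots\subseteq F^{r_0}$ to a flag using the second word. This is not the socle flag, so $\theta(F)<\theta(N)$, as wanted.

Let $S\in\mathcal T$ be nonzero, with no proper nonzero subdiagram in $\mathcal T$. For $N'\in U$ we have $\dim H^0(N',S)\ge\theta(S)>0$. Any nonzero morphism $\phi:N'\to S$ is onto, since its image lies in $\mathcal T$. Hence $\phi_*:H^1(N',N')\to H^1(N',S)$ is onto. On the dense open subset of $U$ where $\dim H^0(-,S)$ is locally constant, $\phi$ extends along every tangent vector to $U$, which means that $\phi_*=0$. So $H^1(N',S)=0$ on this subset.

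Every $N\in U$ has a finite filtration whose quotients are such diagrams $S$. For $N'$ in a dense open subset of $U$, the functor $H^1(N',-)$ therefore vanishes on all the steps of this filtration. The surjections $N'\to S$ then lift to these steps, and $N$ is a quotient of a sum of copies of $N'$.

In particular the open set $\{(N,N')\mid H^1(N',N)=0\}$ is dense in $U\times U$, and so is its transpose. We can thus choose $N$, and then $N'$ as above, such that moreover $H^1(N,N')=0$. Since $H^1(N,-)$ is right exact, we get $H^1(N,N)=0$. Now \eqref{eq:euler} gives $\hom(N,N)=(\alpha,\alpha)/2$, and $N$ is rigid by \eqref{eq:CB}.
\end{proof}

\section{Comparison: the canonical basis}\label{sec:can}

\subsection{Newton polytopes and open orbits}

\begin{theorem}\label{thm:can}
For every component $Z$ and every word $\bi$ we have $\Newt_\bi(b_Z)=\Newt_\bi(Z)$, and $\bb_Z(e^{(a)})=1$ at each vertex $a$. The dual canonical basis is valuatively independent.
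\end{theorem}

\begin{proof}
Fix a weight, a long word and a monomial order. By Theorem \ref{thm:vertex}, the components are totally ordered by $\lead(\rho_Z)$. By \ref{C2} we have $\lead(b_Z)\preceq\lead(\rho_Z)$. The matrix expressing the $b_Z$ in terms of the $\rho_Z$ is therefore triangular. By \eqref{eq:vertexone}, its diagonal entries are the non-negative integers $b_Z(e^{(a)})$ with $a=\lead(\rho_Z)$. Its inverse is integral by \ref{C1}, so these entries equal $1$. Then $\bb_Z(e^{(a)})=1$, again by \ref{C1}. Thus $\lead(b_Z)=\lead(\rho_Z)$ for every monomial order, and all the claims follow.
\end{proof}

Since the polytopes determine the component, we get in particular $\bb_Z^*=\bb_{DZ}$.

\begin{theorem}\label{thm:open}
Let $M$ be a rigid module of dimension vector $\alpha$. If $f\in\cA_\alpha$ satisfies $\Newt_\bi(f)\subseteq\Newt_\bi(M)$ for all words $\bi$, then $f$ is a multiple of $\varphi_M$. In particular $b_M=\rho_M$.
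\end{theorem}

\begin{proof}
Take a long word. After subtracting a multiple of $\varphi_M$, we may assume that the vertex $s(M)$ is not in $\Newt_\bi(f)$. Suppose that some $\rho_Z$ occurs in $f$. By Theorem \ref{thm:vertex}, $\Newt_\bi(Z)$ is contained in $\Newt_\bi(M)$ and does not contain $s(M)$. Propositions \ref{prop:hom} and \ref{prop:crit} give $\hom(M,Z)<\hom(M,M)$. Proposition \ref{prop:hom} for $DM$, $DZ$ and the reversed word gives $\hom(Z,M)\le\hom(M,M)$. By \eqref{eq:CB},
\[
\ext^1(M,Z)<2\hom(M,M)-(\alpha,\alpha)=0\,,
\]
which is absurd. So $f=0$. The last claim follows from Theorem \ref{thm:can}.
\end{proof}

\begin{remark}
By \ref{C2}, the theorem applies to $b_Z$ as soon as the singular support of $P_Z$ contains $M$. A rigid component therefore appears in the characteristic cycle of only one of the sheaves $P_Z$.
\end{remark}

\subsection{Products}

\begin{theorem}\label{thm:product}
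Let $M$ be rigid. Then $b_M$ is real. For a component $Z$, set $h=\hom(M,Z)$ and $e=\ext^1(M,Z)$. If $e=0$ then $\bb_M\bb_Z=v^h\bb_{M*Z}$. If $e>0$ then
\[
\bb_M\bb_Z=v^h\,\bb_{M*Z}+v^{h-e}\,\bb_{Z*M}+\sum_{Z'}\gamma_{Z'}\bb_{Z'}\,,
\]
where the components are distinct and all exponents in the $\gamma_{Z'}$ lie strictly between $h-e$ and $h$. Up to shifts, $L_M\circ L_Z$ has head $L_{M*Z}$ and socle $L_{Z*M}$.
\end{theorem}

\begin{proof}
As $M\oplus M$ is rigid, \ref{S1} and Theorem \ref{thm:open} give $b_M^2=\varphi_{M\oplus M}=b_{M\oplus M}$. So $b_M$ is real, and we use the notation of Theorem \ref{thm:KKKO} for it. Let $\alpha$ and $\beta$ be the weights of $M$ and $Z$.

Take a long word and the order $\prec^+_\theta$, with $\theta=\langle s(M),-\rangle$. Let $N$ be generic in $Z$. By Theorem \ref{thm:can} and Proposition \ref{prop:crit}, the leading exponents of $\bb_M$ and $\bb_Z$ are $s(M)$ and $a(N^+)$. By \eqref{eq:shuffle}, the leading exponent of the product is their sum, with coefficient $v^{\theta(N^+)}=v^h$. The basis vectors have distinct leading exponents. Hence $\bb_{M*Z}$ has coefficient $v^h$ in the product, and by Proposition \ref{prop:hom} every $\bb_{Z'}$ that occurs satisfies
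\begin{equation}\label{eq:sub}
\hom(M,Z')\le(\alpha,\alpha)/2+h\,.
\end{equation}

We prove that $d^+(Z)=h$ by induction on $\delta(Z)$. We have just seen that $d^+(Z)\ge h$, and equality is clear if $\delta(Z)=0$. Otherwise let $Z'$ index the head. Then $\delta(Z')<\delta(Z)$, so that
\[
d^+(Z)+(\alpha,\alpha)/2=d^+(Z')=\hom(M,Z')\,.
\]
We conclude by \eqref{eq:sub}. By Theorem \ref{thm:KKKO}(1), the head is indexed by $M*Z$.

Apply this to $DM$ and $DZ$, and use $*$. The largest exponent in $\bb_Z\bb_M$ is then $\hom(Z,M)$, and it is carried by $\bb_{Z*M}$. By \eqref{eq:sym}, \eqref{eq:shuffle} and \ref{C1}, the coefficients of $\bb_M\bb_Z$ are obtained from those of $\bb_Z\bb_M$ by inverting $v$ and multiplying by $v^{(\alpha,\beta)}$. Hence $d^-(Z)=(\alpha,\beta)-\hom(Z,M)=h-e$, and this exponent is carried by $\bb_{Z*M}$. Theorem \ref{thm:KKKO}(1) gives the rest.
\end{proof}

\subsection{Real vectors}

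\begin{theorem}\label{thm:real}
The vector $b_Z$ is real if and only if $Z$ contains an open orbit.
\end{theorem}

\begin{proof}
One implication is part of Theorem \ref{thm:product}. Assume that $b_Z$ is real, of weight $\alpha$. Nothing changes if we embed $Q$ as a full subquiver of a larger one, so we may assume that $Q$ is connected and not Dynkin. The powers of a Coxeter word are then reduced \cite{Sp}, and we choose $\bi$ long and reduced. Set $s=s(Z)$ and $\theta=\langle s,-\rangle$. We check the criterion of Proposition \ref{prop:crit}.

\medskip

We have $\Lambda(L_Z,L_Z)=0$. By Theorem \ref{thm:can}, $s$ is the lexicographically largest exponent of $b_Z$. Lemma \ref{lem:R} thus gives $\langle s,a\rangle\le\langle a,s\rangle$ for every exponent $a$ of $b_Z$. By \eqref{eq:sym}, this reads $\theta(a)\le\theta(s)$. So $s$ maximizes $\theta$ on $\Newt_\bi(b_Z)=\Newt_\bi(Z)$.

\medskip

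It remains to see that it is the only maximum. For a component $Z'$ whose modules have flags, let $a^\pm(Z')$ be the leading exponent of $b_{Z'}$ for $\prec_\theta^\pm$. We know that $a^+(Z)=s$, and we have to show that $w=s-a^-(Z)$ is zero.

Suppose that $\bb_Z\bb_{Z'}$ is $v^m$ times a basis vector. Comparing leading coefficients in \eqref{eq:shuffle} for the two orders, we get
\[
\langle a^-(Z),a^-(Z')\rangle=m=\langle s,a^+(Z')\rangle=\langle s,a^-(Z')\rangle\,.
\]
The last equality holds because $\theta$ takes the same value on $a^+(Z')$ and $a^-(Z')$. Hence $\langle w,a^-(Z')\rangle=0$.

Now let $Y$ be any component whose modules have flags. For $n\gg0$, Theorem \ref{thm:KKKO}(3) shows that the previous paragraph applies to all the terms of $\bb_Z^n\bb_Y$ whose modules have flags. One of these terms has leading exponent $na^-(Z)+a^-(Y)$. Letting $n$ vary, we obtain $\langle w,a^-(Y)\rangle=0$.

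The exponents $a^-(Y)$ are the leading exponents of all the nonzero polynomials $f_\bi$, for $f\in\cA$. We claim that they span $\mathbb Q^r$. As $\bi$ is reduced, each $t_k$ is algebraic over the image of $\cA$; this follows for instance from the Chamber Ansatz \cite{GLS3}. In a relation $\sum_jf_jt_k^j=0$, two terms must have the same leading exponent. A nonzero multiple of the $k$-th coordinate vector is thus a difference of two exponents $a^-(Y)$, which proves the claim. The form \eqref{eq:form} is non-degenerate, so $w=0$.
\end{proof}

Let $Q$ be the equioriented quiver of type $A$. Its orbits are indexed by multisegments $\mathfrak m$, and we write $Z_{\mathfrak m}$ for the closure of the conormal bundle. Let $\pi(\mathfrak m)$ be the irreducible representation of a $p$-adic general linear group attached to $\mathfrak m$, on a fixed cuspidal line. The assignment $\pi(\mathfrak m)\mapsto b_{Z_{\mathfrak m}}$ turns parabolic induction $\times$ into the product of $\cA$ (see \cite{LNT}). We obtain the criteria conjectured by Lapid--M\'inguez.

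\begin{corollary}
The representation $\pi(\mathfrak m)\times\pi(\mathfrak m)$ is irreducible if and only if $Z_{\mathfrak m}$ contains an open orbit. In that case, $\pi(\mathfrak m)\times\pi(\mathfrak m')$ is irreducible if and only if $\Ext^1_\Pi$ vanishes generically on $Z_{\mathfrak m}\times Z_{\mathfrak m'}$.
\end{corollary}

\section{Comparison: the Mirkovi\'c--Vilonen basis}\label{sec:MV}

In this section $\mathfrak n$ is the Lie algebra of a maximal unipotent subgroup $\mathsf N$ of a semisimple group of \emph{arbitrary} type. Then $\cA=\C[\mathsf N]$, and the definitions of \S\ref{ss:newton} still make sense. We let $U(\mathfrak n)$ act on $\cA$ by $(u\cdot f)(u')=f(u'u)$. A check marks the objects attached to the dual root system, and $\check G$ is the corresponding simply connected group.

\subsection{Recollection on MV cycles}

Let $\cO=\C[[z]]$, $\mathcal K=\C((z))$ and $\Gr=\check G(\mathcal K)/\check G(\cO)$, with base point $L_0$. For $\mu$ in the root lattice of $\mathfrak n$, set $S^\mu_\pm=\check{\mathsf N}_\pm(\mathcal K)z^\mu L_0$. A \emph{stable MV cycle} of weight $\alpha$ is an irreducible component of the closure of $S_+^0\cap S_-^{-\alpha}$. If $\omega$ denotes the Chevalley involution, then $Y\mapsto Y^\dagger=z^{-\alpha}\omega(Y)$ is an involution on these cycles.

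Fix a reduced word $\bi$ for the longest element of the Weyl group. Let $\Sigma\subseteq\N^r$ be the set of string parameters of $B(\infty)$. For a nonzero homogeneous $f\in\cA$, let $s(f)$ be the lexicographically largest exponent of $f_\bi$. The MV basis $(m_Y)$ of $\cA$ is indexed by the stable MV cycles. We use the following facts.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} The MV basis is biperfect \cite[\S\S2, 6]{BKK}. Consequently $Y\mapsto s(m_Y)$ is a weight-preserving bijection onto $\Sigma$, the corresponding coefficient of $m_Y$ is $1$, and the basis contains the flag minors. Moreover, for every nonzero homogeneous $f$, applying $e_{i_1},e_{i_2},\dots,e_{i_r}$ in turn as many times as possible ends with a nonzero constant, and the exponents used form $s(f^*)$.
\item\label{M2} If $m_{Y'}$ occurs in $e_i\cdot m_Y$, then $Y'\subset Y$ \cite[\S5]{BKK}, \cite[\S3]{BGL}.
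\item\label{M3} Let $\check x_i$ be the simple root subgroups of $\check{\mathsf N}=\check{\mathsf N}_+$. For a word $\bj=(j_1,\dots,j_p)$ and $c\in\Z^p$, the closure $Y(\bj,c)$ of
\[
\check x_{j_1}(z^{-c_1}\cO)\cdots\check x_{j_p}(z^{-c_p}\cO)\,L_0
\]
is a stable MV cycle. The map $a\mapsto Y_a=Y(\bi,c(a))$, where
\[
c(a)_k=a_k+\sum_{l>k}a_l\,\check\alpha_{i_k}(\alpha_{i_l})\,,
\]
is a weight-preserving bijection from $\Sigma$ onto the set of stable MV cycles. Both statements come from Baumann--Gaussent's description of the crystal operators \cite[\S4]{BG}.
\end{enumerate}

For a word $\bj$, a vector $c$ and a nonzero $f$, in $\cA$ or in $\check\cA$, set
\[
\nu_{\bj,c}(f)=\max\{c\cdot p\mid f(e^{(p)}u)\ne0\text{ for some }u\}\,.
\]
For $a\in\Sigma$ we write $\nu_a=\nu_{\bi,c(a)}$, viewed as a function on $\check\cA$. Symmetrically, $\check a\in\check\Sigma$ gives a function $\nu_{\check a}$ on $\cA$.

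\subsection{Reciprocity}

Let $f\in\check\cA$ be nonzero of weight $\check\beta$. Every point of $\Gr$ can be written $L=z^\mu nL_0$ with $n\in\check{\mathsf N}(\mathcal K)$, and we set
\[
D_f(L)=\max_{u\in U(\check{\mathfrak n})}\big(-\val\,(u\cdot f)(n)\big)\,.
\]
This does not change when $n$ is multiplied on the right by an element of $\check{\mathsf N}(\cO)$. For an irreducible closed subvariety $Y\subset\Gr$, let $\mu(Y)$ and $D_f(Y)$ be the generic values of $\mu$ and $D_f$. Expanding $(u\cdot f)(n)$ in the coordinates of \ref{M3} gives
\begin{equation}\label{eq:Dnu}
D_f\big(Y(\bj,c)\big)=\nu_{\bj,c}(f)\,.
\end{equation}
By \ref{M3}, every $\nu_{\bj,c}$ on $\check\cA$ is therefore one of the $\nu_a$. The same holds with the two groups exchanged.

\begin{lemma}\label{lem:semi}
Let $\lambda_i$ be the largest integer such that $e_i^{\lambda_i}\cdot f\ne0$. If $Y'\subseteq Y$ and $\mu(Y')=\mu(Y)-p\alpha_i$, then
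\[
D_f(Y)\ge D_f(Y')+p\big(\check\beta(\alpha_i)-\lambda_i\big)\,.
\]
\end{lemma}

\begin{proof}
Let $\lambda$ be the dominant weight of $\check G$ with $\lambda(\alpha_j)=\lambda_j$ for all $j$. The simple module with lowest weight $-\lambda$ is $V=U(\check{\mathfrak n})/\sum_jU(\check{\mathfrak n})e_j^{\lambda_j+1}$. So $f$ factors through a linear form $\xi$ on $V$, supported in weight $\check\beta-\lambda$. Consider the function
\[
gL_0\longmapsto\max_{y\in V}\big(-\val\xi(gy)\big)\,.
\]
It is at most $m$ exactly when $\xi(gV)\subseteq z^{-m}\cO$, which is a closed condition. Its generic value on $Y'$ is thus at most its generic value on $Y$. Its value at $L=z^\mu nL_0$ is $D_f(L)-(\check\beta-\lambda)(\mu)$, whence the result.
\end{proof}

For $a\in\Sigma$, set $m_a=(m_{Y_a^\dagger})^*$. These vectors form the image of the MV basis under $*$.

\begin{proposition}\label{prop:recip}
For all $a\in\Sigma$ and all nonzero homogeneous $f\in\check\cA$, we have
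\[
\nu_{s(f^*)}(m_a)\le\nu_a(f)\,.
\]
\end{proposition}

\begin{proof}
Set $\check a=s(f^*)$, $f_0=f$ and $f_k=e_{i_k}^{\check a_k}\cdot f_{k-1}$. By \ref{M1}, $f_r$ is a nonzero constant. So $f_{k-1}$ has weight $\sum_{l\ge k}\check a_l\check\alpha_{i_l}$. For $f_{k-1}$ and $i=i_k$, the factor $\check\beta(\alpha_i)-\lambda_i$ of Lemma \ref{lem:semi} is then exactly $c(\check a)_k$.

Suppose that $m_a(e^{(p)}u)\neq0$, that is, $e_{i_r}^{p_r}\cdots e_{i_1}^{p_1}\cdot m_{Y_a^\dagger}\ne0$. Let $\alpha$ be the weight of $a$. By \ref{M2} there is a descending chain of stable MV cycles starting at $Y_a^\dagger$, whose $k$-th term has weight $\alpha-\sum_{l\le k}p_l\alpha_{i_l}$. Applying $z^{-\alpha}\omega$, we get a chain
\[
Y_a=Y'_0\supseteq Y'_1\supseteq\dots\supseteq Y'_r\,,\qquad\mu(Y'_k)=\mu(Y'_{k-1})-p_k\alpha_{i_k}\,.
\]
By definition $D_{f_{k-1}}\ge D_{f_k}$, so Lemma \ref{lem:semi} gives
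\[
D_{f_{k-1}}(Y'_{k-1})\ge D_{f_k}(Y'_k)+p_k\,c(\check a)_k\,.
\]
We sum over $k$. Since $D_{f_r}=0$, we find $D_f(Y_a)\ge c(\check a)\cdot p$, and we conclude by \eqref{eq:Dnu}.
\end{proof}

\begin{theorem}\label{thm:MV}
The MV basis is valuatively independent.
\end{theorem}

\begin{proof}
By \ref{M1}, $\kappa(a)=s(m_a^*)$ defines a weight-preserving permutation of $\Sigma$, and similarly of $\check\Sigma$. Proposition \ref{prop:recip} for the two groups gives
\[
\nu_{\kappa\check a}(m_a)\le\nu_a(\check m_{\check a})\quad\text{and}\quad\nu_{\kappa a}(\check m_{\check a})\le\nu_{\check a}(m_a)\,.
\]
Add these inequalities over the finitely many $a$ and $\check a$ of two given weights. The two sides have the same sum, so all the inequalities are equalities.

Now let $g\in\cA$ be nonzero and homogeneous. Among the $m_a$ that occur in $g$, take the one with $\kappa a$ lexicographically largest, so that $\kappa a=s(g^*)$. For every $\check a$, Proposition \ref{prop:recip} gives
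\[
\nu_{\check a}(m_a)=\nu_{\kappa a}(\check m_{\check a})\le\nu_{\check a}(g)\,.
\]
Removing the term $m_a$ from $g$ thus does not increase $\nu_{\check a}$. By induction on the number of terms, $\nu_{\check a}(m)\le\nu_{\check a}(g)$ for every vector $m$ of the basis $(m_a)$ that occurs in $g$.

As noted after \eqref{eq:Dnu}, this means that $\nu_{\bj,c}(m)\le\nu_{\bj,c}(g)$ for all $\bj$ and $c$. Add a large constant to all the entries of $c$. The maximum defining $\nu_{\bj,c}$ is then reached on $\Newt_\bj$ whenever this polytope is nonempty, and is much smaller otherwise. Hence $\Newt_\bj(m)\subseteq\Newt_\bj(g)$. So $(m_a)$ is valuatively independent, and reversing words gives the same for the MV basis.
\end{proof}

\subsection{Rigid modules and cluster monomials}

\begin{corollary}\label{cor:MVADE}
In types $A$, $D$, $E$, let $m_Z$ be the MV basis vector with $s(m_Z)=s(Z)$. Then $\Newt_\bj(m_Z)=\Newt_\bj(Z)$ for every word $\bj$. If $Z$ is rigid then $m_Z=\rho_Z=b_Z$.
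\end{corollary}

\begin{proof}
The vectors $m_Z$ and $\rho_Z$ have the same lexicographic leading term, and within each basis the leading exponents are distinct. So each of them occurs in the other. Theorems \ref{thm:vertex} and \ref{thm:MV} give the two inclusions of polytopes, and Theorem \ref{thm:open} gives the last claim.
\end{proof}

In every type, $\C[\mathsf N]$ is a cluster algebra with an initial seed made of flag minors \cite{BFZ,GY}. We include the frozen variables in the clusters. Every element of $\C[\mathsf N]$ is a Laurent polynomial in each cluster. The initial variables are subtraction-free expressions in the coordinates $t_k$ of $\bi$, and define a bijection of $\mathbb R_{>0}^r$ onto itself \cite{BZ}. These two properties are preserved by mutations, so they hold for every cluster.

\begin{corollary}\label{cor:cluster}
In every finite type, all cluster monomials belong to the MV basis.
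\end{corollary}

\begin{proof}
Let $x$ be a cluster monomial, and $m$ an MV basis vector that occurs in it. Write $x_\bi=P/P'$, where $P$ and $P'$ have non-negative coefficients. By Theorem \ref{thm:MV}, the Newton polytope of $m_\bi P'$ is contained in that of $P$. On $\mathbb R_{>0}^r$, a monomial with exponent in this polytope is bounded by the sum of the vertex monomials. Hence $m/x$ is bounded there. But $m/x$ is a Laurent polynomial in the cluster of $x$, and a Laurent polynomial that is bounded on the positive orthant is constant. So $x$ is proportional to $m$.

By \ref{M1}, it remains to see that every cluster variable has lexicographic leading coefficient $1$. This holds in the initial seed. In an exchange relation $yy'=x_1+x_2$, the cluster monomials $x_1$ and $x_2$ are proportional to distinct basis vectors. Their leading exponents are thus distinct, and the property passes to $y'$.
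\end{proof}

\appendix
\section{A lemma on $R$-matrices}\label{app}

We follow the conventions of \cite[\S\S2--3]{KKKO} for symmetric quiver Hecke algebras, with generators $e(\bj)$, $x_l$ and $\tau_l$. For a simple module $L$, let $L_z=\C[z]\otimes L$, where $z$ has degree $2$ and each $x_l$ acts by $x_l+z$. The intertwiners give a $\C[z]$-linear morphism $L_z\circ L'\to L'\circ L_z$. After division by the largest possible power of $z$, it becomes a morphism $R$ whose degree is, by definition, $\Lambda(L,L')$. The morphism $R$ is injective. Indeed, its composite with the intertwiner in the other direction acts on $L_z\otimes L'$ by a power of $z$, up to a sign and a nilpotent operator.

\begin{lemma}\label{lem:R}
Let $L$ and $L'$ be self-dual simple modules with classes $\bb$ and $\bb'$, and fix a word $\bi$. Let $a$ be the lexicographically largest exponent with $\bb(e^{(a)})\ne0$, and let $a'$ be any exponent with $\bb'(e^{(a')})\neq0$. Then
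\[
\Lambda(L,L')\ge\langle a,a'\rangle-\langle a',a\rangle\,.
\]
\end{lemma}

\begin{proof}
Set $n=a+a'$, and let $\bj=i_1^{n_1}\cdots i_r^{n_r}$, viewed as a concatenation of $r$ blocks. Let $y_k$ be the sum of the $x_l$ over the $k$-th block.

The $\C[z]$-module $e(\bj)(L_z\circ L')$ is the direct sum of the spaces $e(\bj)\tau_w(L_z\otimes L')$, where $w$ runs through the shuffles. Let $p(w)_k$ be the number of letters of $L$ that $w$ puts in the $k$-th block. Commuting a polynomial past $\tau_w$ only produces error terms indexed by smaller shuffles in the Bruhat order. In these, the letters of $L$ lie further to the left. Thus the sums over $p(w)\ge p$, for the lexicographic order, form a filtration stable under the $y_k$.

The graded piece $G_p$ is free over $\C[z]$, and $y_k-p_kz$ acts nilpotently on it. Its graded rank is the term of the shuffle formula \eqref{eq:shuffle} indexed by $p$, namely
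\[
q^{-\langle p,n-p\rangle}\,\gamma_p\,,\qquad\gamma_p=\bb(e^{(p)})\,\bb'(e^{(n-p)})\prod_k[n_k]!\,.
\]
In the same way $e(\bj)(L'\circ L_z)$ has a filtration, in the opposite order, with free graded pieces $G'_p$. They have graded rank $q^{-\langle n-p,p\rangle}\gamma_p$, and $y_k-p_kz$ acts nilpotently on them.

By maximality of $a$ we have $G_p=0$ for $p>a$, so $G_a$ is a submodule. The injective map $R$ sends it into the joint generalized eigenspace of the $y_k$ with eigenvalues $a_kz$. The eigenvalues separate the torsion-free pieces $G'_p$. This eigenspace therefore lies in the step of the filtration that ends with $G'_a$, and meets the previous step trivially. We obtain an injective map $G_a\to G'_a$ of degree $\Lambda(L,L')$ between free graded $\C[z]$-modules of the same nonzero rank.

Since $\gamma_a$ is invariant under $q\mapsto q^{-1}$, the average degree of a homogeneous basis is $-\langle a,a'\rangle$ for $G_a$ and $-\langle a',a\rangle$ for $G'_a$. The determinant of our map is a nonzero polynomial in $z$, so it has non-negative degree. This gives $\Lambda(L,L')-\langle a,a'\rangle\ge-\langle a',a\rangle$.
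\end{proof}

\end{document}
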